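\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,booktabs}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}

\newcommand{\e}{\mathbb{E}}
\newcommand{\var}{\mathrm{Var}}
\newcommand{\cov}{\mathrm{Cov}}
\newcommand{\rd}{\,\mathrm{d}}
\newcommand{\cv}{\mathcal{V}}
\newcommand{\tran}{\mathsf{T}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\renewcommand{\emptyset}{\varnothing}

\title{Effective dimension of constant-depth circuits
with spectrally independent inputs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
This paper bounds the effective dimension, in the superposition sense, of
functions of dependent inputs. Linial, Mansour and Nisan showed that a
constant-depth circuit with independent uniform inputs is close to a
polynomial of polylogarithmic degree, and so can be learned in
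quasipolynomial time. Extending that theorem to natural dependent inputs is a
long-standing problem. We prove it for every spectrally independent Markov
random field of bounded degree. This includes the hard-core and Ising models on
arbitrary graphs of bounded degree, all the way to the uniqueness threshold. We
also prove it for dense models, including the Sherrington--Kirkpatrick model at
inverse temperature below $1/4$. The main tool is a Poincar\'e type inequality
whose gain is proportional to the order of interaction and does not involve the
number of inputs. For spectrally independent Ising models with interactions of
bounded operator norm, bounds that hold under all product laws carry over with
only a constant factor and an added $O(\log(1/\varepsilon))$.
\end{abstract}

\smallskip\par\noindent
{\bf AMS Categories:} 68Q32, 60E15, 41A63, 82B20

\section{Introduction}

This paper shows that several classes of functions keep a low effective
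dimension when their $d$ inputs are dependent. A function has effective
dimension at most $s$ if it is close in mean square to a sum of functions of
$s$ inputs each. For binary inputs, such a sum is a polynomial of degree at
most $s$.

The problem we address comes from learning theory. Linial, Mansour and Nisan
\cite{lmn} proved that circuits of constant depth and polynomial size have
polylogarithmic effective dimension under the uniform law. They can then be
learned from random examples by polynomial regression. The proof needs
independent inputs, and it has long been asked which dependent laws allow the
same conclusion. Recent answers require a graph of polynomial growth
\cite{cgmv}, or a local sampling algorithm \cite{fyyz}. One would like instead
to assume only the condition that underlies fast mixing of the Gibbs sampler.
That condition is spectral independence~\cite{alo}.

Our bounds parallel those of Owen \cite{owen}, who studied quadrature with independent
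uniform inputs. He applied a one-variable Poincar\'e inequality once for each
variable in an ANOVA component. The gains compound, so interactions of high
order carry little variance, uniformly over a ball of functions. Spectral
independence is a Poincar\'e type inequality for sums of one-variable
functions. We show that its gains also compound with the order of interaction,
although dependence prevents us from taking the variables one at a time. We then
reveal enough about the inputs to make them conditionally independent, and use
the ordinary ANOVA for what remains.

The result for a circuit of depth $D$ with $M$ gates is as follows. Let
$L=\log_2(2Md/\varepsilon)$ and let the inputs be spectrally independent with
parameter $\eta$. Then interactions of order at most $s$ approximate the
circuit with mean squared error $O(\varepsilon)$, where
\begin{itemize}
\item $s=O(L^{D+2})$ for Markov random fields of bounded degree, with hard
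constraints allowed,
\item $s=O(L^{D+1})$ for Ising models whose interaction matrix has bounded
operator norm, with arbitrary external fields, and
\item $s=O(L^{2+D(1+\eta)})$ for any law on $\{0,1\}^d$ whose one-site
conditional probabilities are bounded away from zero.
\end{itemize}
In each case circuits can be learned in time $d^{O(s)}$, even with arbitrary
label noise. The learner need not know the law or its graph.

The paper is arranged as follows. Section~\ref{sec:notation} defines effective
dimension, spectral independence and the laws we study.
Section~\ref{sec:literature} reviews earlier work. Section~\ref{sec:poincare}
proves the main inequality. Section~\ref{sec:effdim} uses it to bound effective
dimension through conditional laws. Section~\ref{sec:bounds} works out the
bounds for circuits, tabulates some models, and treats halfspaces, monotone
functions and Sobolev balls. Section~\ref{sec:conclusions} describes what is
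left open.

\section{Notation}\label{sec:notation}

The input is $X=(X_1,\dots,X_d)$ with law $\mu$ and $d\ge2$. Each $X_j$ takes
values in a finite set or an interval. Subsets of $1{:}d=\{1,\dots,d\}$ are
written $u$ and $v$, with complement $-u$ and subvector $X_u$. We shorten
$u\cup\{j\}$ to $u+j$ and $v\setminus\{j\}$ to $v-j$. Inner products and norms
are those of $L^2$, and $\sigma^2(f)$ is the variance of $f(X)$. The standard
normal distribution function is $\Phi$.

\subsection{Effective dimension}

Let $\cv_s$ be the closed span in $L^2(\mu)$ of the functions of $X_u$, for
$|u|\le s$. The distance from $f$ to $\cv_s$ is
\begin{align}\label{eq:dual}
e_s(f)=\sup\{\langle\phi,f\rangle\mid \phi\perp\cv_s,\ \Vert\phi\Vert\le1\}.
\end{align}
The effective dimension of $f$ at level $1-\varepsilon$ is the least $s$ with
$e_s(f)^2\le\varepsilon\sigma^2(f)$. For finite alphabets, $\cv_s$ consists of
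the polynomials of degree at most $s$ in the indicators $1\{x_j=a\}$.

If the inputs are independent, then $f$ has an orthogonal ANOVA decomposition
$f=\sum_uf_u$ with $\e(f\mid X_v)=\sum_{u\subseteq v}f_u$. In that case
$e_s(f)^2=\sum_{|u|>s}\sigma^2_u$ for $\sigma_u^2=\Vert f_u\Vert^2$, and we
recover the superposition dimension of \cite{cmo}. The same decomposition
applies to independent blocks of inputs. Then $u$ ranges over unions of blocks,
and $|u|$ still counts inputs.

\subsection{Spectral independence}

Let $\eta\ge0$. The law $\mu$ is $\eta$-spectrally independent if
\begin{align}\label{eq:si}
\Bigl\Vert\sum_{j\notin u}a_j\Bigr\Vert^2\le(1+\eta)\sum_{j\notin u}\Vert a_j\Vert^2
\end{align}
whenever $u\subseteq1{:}d$ and each $a_j$ is a square integrable function of
$X_{u+j}$ with $\e(a_j\mid X_u)=0$. Product laws have $\eta=0$.

For finite alphabets this is the usual definition \cite{alo,clv21}. That
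definition bounds by $\eta$ the largest eigenvalue of the influence matrix,
given any feasible value of any $X_u$. The matrix has entries
$\Pr(X_j=b\mid X_i=a)-\Pr(X_j=b)$ for $i\ne j$, and zeros for $i=j$. It is
self-adjoint on $\bigoplus_jL^2(X_j)$ with quadratic form
$\sum_{i\ne j}\cov(g_i(X_i),g_j(X_j))$, which gives the equivalence.

Our bounds are expressed through the increasing function
$$
\theta(\delta)=\frac{\delta^{1+\eta}}{1+\eta},\qquad 0<\delta<1.
$$

\subsection{Laws and circuits}

We consider three types of law.
\begin{itemize}
\item[(M)] \emph{Markov fields.} The alphabets are finite and
$\mu(x)\propto\prod_c\psi_c(x_c)$, where $\psi_c\ge0$ and $c$ runs over the
cliques of a graph on $1{:}d$ with degrees at most $\Delta$, for some
$\Delta\ge2$.
\item[(Q)] \emph{Quadratic models.} Here
$\mu(\mathrm{d}x)\propto\exp(x^\tran Jx/2)\prod_j\nu_j(\mathrm{d}x_j)$, where
the $\nu_j$ are finite measures on $[-1,1]$ and $0\preceq J\preceq BI$ for some
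$B>0$.
\item[(N)] \emph{Nondegenerate binary laws.} Here $X\in\{0,1\}^d$, and
$\Pr(X_j=a\mid X_{-j})\ge b>0$ for all $j$ and $a\in\{0,1\}$.
\end{itemize}
A multiple of the identity in $J$ can be absorbed into the $\nu_j$. So (Q)
covers every symmetric $J$ whose eigenvalues lie in an interval of length $B$.
Ising models have $\nu_j$ supported on $\{-1,1\}$.

Circuits act on inputs with at most $q\ge2$ values each. They are built from
literals $1\{x_j\in A\}$ using $M$ AND and OR gates of unbounded fan-in, in $D$
alternating layers. Their values are $0$ and $1$. A DNF of width $w$ is an OR
of ANDs of at most $w$ literals each.

\section{Literature on low order approximation}\label{sec:literature}

The theorem of \cite{lmn} rests on H\aa stad's switching lemma \cite{hastad}
and on Fourier analysis. Furst, Jackson and Smith \cite{fjs} extended it to
biased independent bits. Blais, O'Donnell and Wimmer \cite{bow} used the ANOVA
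to study regression under arbitrary product laws and small mixtures of them.
Some condition on $\mu$ is necessary. Minsky and Papert \cite{mp} gave a depth
two circuit that is not the sign of any polynomial of degree below $cd^{1/3}$.
By linear programming duality, there is a law under which its $\pm1$ version is
orthogonal to all of those polynomials.

Kanade and Mossel \cite{km} proposed extending the theory to Markov random
fields, with eigenvectors of the Gibbs sampler replacing the Fourier basis. The
closest results to ours are in two recent preprints. Chandrasekaran, Gaitonde,
Moitra and Vasilyan \cite{cgmv} learn constant-depth circuits in
quasipolynomial time, given strong spatial mixing on a graph of polynomial
growth. They also treat monotone functions and halfspaces. Their two
assumptions make the influences summable, so they imply \eqref{eq:si}. Feng,
Yang, Yu and Zhang \cite{fyyz} replace the growth condition by the existence of
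an efficient local sampler, and apply this to hard-core and Ising models of
bounded degree. These two preprints are described from memory, and no proof
below uses them. We know of no earlier result for circuits that reaches the
uniqueness threshold on general graphs, or that covers the
Sherrington--Kirkpatrick model.

Spectral independence was introduced by Anari, Liu and Oveis Gharan \cite{alo},
building on the local-to-global theorem of Alev and Lau \cite{al}. The case
$s=0$ of our Theorem~\ref{thm:main} is a form of that theorem; see also
\cite{clv21}. Higher order parts of the spectrum are studied in
\cite{ko,ddfh,gk}. The approximate decompositions of \cite{ko,ddfh} need local
correlations that are small in terms of $d$. What we need is a gain of a factor
$s+1$ with $\eta$ fixed and $d$ arbitrary.

In statistics, the spaces $\cv_s$ for dependent inputs appear in the work of
Stone \cite{stone} and Hooker \cite{hooker}.

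\section{A Poincar\'e type inequality for interactions}\label{sec:poincare}

Let $S$ be a random subset of $1{:}d$, independent of $X$, that contains each
index independently with probability $p=1-\delta$. We call $\delta$ its erasure
rate. Put $w(u)=\Pr(S=u)=p^{|u|}(1-p)^{d-|u|}$. For $\phi\in L^2(\mu)$ define
$$
\phi^u=\e(\phi\mid X_u),\qquad \tau_u=\Vert\phi^u\Vert^2,\qquad
F(p)=\sum_uw(u)\tau_u .
$$
Thus $F(p)$ is the mean square of $\e(\phi\mid S,X_S)$.

For independent inputs, $F(p)=\sum_up^{|u|}\Vert\phi_u\Vert^2$, and every
variable in an interaction costs a factor $p$. That formula fails under
dependence. We work instead with $pF'(p)/F(p)$, which for independent inputs is
an average order of interaction. Showing that such a ratio is monotone is the
frequency function method of Almgren \cite{almgren}. Our use of it was suggested
by the monotone Rayleigh quotient of Klartag and Putterman \cite{kp} for
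Gaussian convolutions of log-concave laws.

\begin{theorem}\label{thm:main}
Let $\mu$ be $\eta$-spectrally independent, let $s\ge0$, and let
$\phi\perp\cv_s$. Then for $0<p<1$ and $\delta=1-p$,
\begin{align}\label{eq:poincare}
pF'(p)\ge(s+1)(1-p)^\eta F(p),
\end{align}
and
\begin{align}\label{eq:decay}
F(1-\delta)\le\exp\bigl(-(s+1)\theta(\delta)\bigr)\Vert\phi\Vert^2 .
\end{align}
\end{theorem}

\begin{proof}
We may suppose that $\phi\ne0$. Then $F(p)\ge p^d\Vert\phi\Vert^2>0$. For
$j\notin u$ let $a_{u,j}=\phi^{u+j}-\phi^u$. It is a function of $X_{u+j}$ with
$\e(a_{u,j}\mid X_u)=0$ and $\Vert a_{u,j}\Vert^2=\tau_{u+j}-\tau_u$.
Differentiating $F$ gives
\begin{align}
(1-p)F'&=\sum_uw(u)\sum_{j\notin u}\Vert a_{u,j}\Vert^2,\label{eq:first}\\
(1-p)^2F''&=\sum_uw(u)\sum_{\substack{i,j\notin u\\i\ne j}}
(\tau_{u+i+j}-\tau_{u+i}-\tau_{u+j}+\tau_u),\label{eq:second}
\end{align}
where the pairs $(i,j)$ are ordered.

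Let $\chi^v=\sum_{j\in v}a_{v-j,j}$. We have
$\langle\phi^v,a_{v-j,j}\rangle=\Vert a_{v-j,j}\Vert^2$ and
$w(u+j)=w(u)p/(1-p)$. So by \eqref{eq:first},
\begin{align}\label{eq:inner}
\sum_vw(v)\langle\phi^v,\chi^v\rangle
=\sum_vw(v)\sum_{j\in v}\Vert a_{v-j,j}\Vert^2=pF'.
\end{align}

Next we bound $\sum_vw(v)\Vert\chi^v\Vert^2$. Its diagonal terms sum to $pF'$.
For an off-diagonal term, write $v=u+i+j$ and $c=\phi^v-\phi^u$. Then
$a_{v-i,i}=c-a_{u,j}$ and $a_{v-j,j}=c-a_{u,i}$. Also
$\e(c\mid X_{u+i})=a_{u,i}$, so that
$\langle c,a_{u,i}\rangle=\Vert a_{u,i}\Vert^2$, and likewise for $j$.
Therefore
\begin{align*}
\langle a_{v-i,i},a_{v-j,j}\rangle
&=\Vert c\Vert^2-\Vert a_{u,i}\Vert^2-\Vert a_{u,j}\Vert^2
+\langle a_{u,i},a_{u,j}\rangle\\
&=(\tau_{u+i+j}-\tau_{u+i}-\tau_{u+j}+\tau_u)+\langle a_{u,i},a_{u,j}\rangle .
\end{align*}
For each $u$, condition \eqref{eq:si} says that
$\sum_{i\ne j}\langle a_{u,i},a_{u,j}\rangle\le\eta\sum_j\Vert a_{u,j}\Vert^2$.
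Now $w(v)=w(u)p^2/(1-p)^2$, and so \eqref{eq:first} and \eqref{eq:second} give
\begin{align}\label{eq:chi}
\sum_vw(v)\Vert\chi^v\Vert^2\le pF'+p^2F''+\frac{\eta p^2}{1-p}F'.
\end{align}
By \eqref{eq:inner}, \eqref{eq:chi} and the Cauchy--Schwarz inequality,
$$
(pF')^2\le F\Bigl(pF'+p^2F''+\frac{\eta p^2}{1-p}F'\Bigr).
$$
In terms of $N=pF'/F$, this reads
$$
pN'=\frac{pF'+p^2F''}F-N^2\ge-\frac{\eta p}{1-p}N .
$$
Hence $(1-p)^{-\eta}N(p)$ is nondecreasing on $(0,1)$.

Because $\phi\perp\cv_s$, we have $\tau_u=0$ for $|u|\le s$. The polynomial $F$
then has a zero of order at least $s+1$ at $p=0$, and $N(p)$ tends to that order
as $p\downarrow0$. This proves \eqref{eq:poincare}. Finally
$F(1)=\Vert\phi\Vert^2$ and
$$
\log\frac{F(1)}{F(1-\delta)}=\int_{1-\delta}^1\frac{N(p)}p\rd p
\ge(s+1)\int_{1-\delta}^1(1-p)^\eta\rd p=(s+1)\theta(\delta).\qedhere
$$
\end{proof}

Equality holds in \eqref{eq:poincare} for a product of $s+1$ independent uniform
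signs, where $\eta=0$. The power of $\delta$ in \eqref{eq:decay} is the right
one for every integer $\eta$. To see this, let $X$ consist of $1+\eta$ copies of
each of those signs. This law satisfies \eqref{eq:si}, and the product $\phi$ of
the $s+1$ signs is orthogonal to $\cv_s$. It has
$F(1-\delta)=(1-\delta^{1+\eta})^{s+1}\ge\exp(-2(s+1)\delta^{1+\eta})$ for
$\delta\le1/2$.

\section{Effective dimension under dependence}\label{sec:effdim}

Theorem~\ref{thm:main} says that a high order interaction can hardly be
predicted once a few inputs are erased. It must then be nearly orthogonal to
any $f$ that is simple given the other inputs. We use three meanings of simple:
nearly constant, of low conditional ANOVA order, and computed by a shallow
decision tree.

The first leads to a bound for a whole ball of functions. Let
$\mathcal{I}(f)=\sum_j\e\,\var(f\mid X_{-j})$. For independent inputs,
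$\mathcal{I}(f)=\sum_u|u|\sigma^2_u$.

\begin{proposition}\label{prop:ball}
Let $C\ge1$, and suppose that the Poincar\'e inequality
\begin{align}\label{eq:gibbs}
\e\,\var(f\mid X_u)\le C\sum_{j\notin u}\e\,\var(f\mid X_{-j})
\end{align}
holds for all $u$ and all $f\in L^2(\mu)$. Then $\mu$ is $(C-1)$-spectrally
independent. If $\sigma^2(f)=1$, $\mathcal{I}(f)\le\rho$ and $0<\varepsilon<1$,
then $e_s(f)^2\le\varepsilon$ whenever
$s+1\ge C(4C\rho/\varepsilon)^C\log(4/\varepsilon)$.
\end{proposition}

\begin{proof}
Taking $f=\sum_ja_j$ in \eqref{eq:gibbs} gives \eqref{eq:si}, as observed in
\cite{ajkpv}. For the second claim, center $f$, take $\phi$ as in
\eqref{eq:dual}, and let $S$ have erasure rate
$\delta=\varepsilon/(4C\rho)$. This is below $1$ because $C\rho\ge1$ by
\eqref{eq:gibbs}. Averaging \eqref{eq:gibbs} over $u=S$ gives
$\e\,\var(f\mid S,X_S)\le C\delta\rho=\varepsilon/4$. Then by \eqref{eq:decay},
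$$
\langle\phi,f\rangle=\e\,\cov(\phi,f\mid S,X_S)+\e(\phi^Sf^S)
\le\sqrt\varepsilon/2+e^{-(s+1)\theta(\delta)/2}\le\sqrt\varepsilon.\qedhere
$$
\end{proof}

Condition \eqref{eq:gibbs} says that the Gibbs sampler has a spectral gap of
optimal order under every conditioning. So that property is enough for all of
our uses of \eqref{eq:si}.

\subsection{Conditional ANOVA}

A \emph{$\delta$-observation} is a random quantity $Z=h(S,X_S,R)$, where $S$ has
erasure rate $\delta$, and $X$, $S$ and the auxiliary variable $R$ are
independent. It \emph{splits} $\mu$ if it determines a partition of $1{:}d$ into
blocks $K$ such that the $X_K$ are independent given $Z$. We then write $f^Z_u$
for the ANOVA components of $f$ under the conditional law, and set
$$
r_m(f)^2=\e\sum_{|u|>m}(f^Z_u)^2 .
$$

\begin{theorem}\label{thm:transfer}
Let $\mu$ be $\eta$-spectrally independent and split by a $\delta$-observation.
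Then for $f\in L^2(\mu)$ and integers $m,s\ge0$,
\begin{align}\label{eq:transfer}
e_s(f)\le r_m(f)+2^{m/2}e^{-(s+1)\theta(\delta/2)/2}\,\sigma(f).
\end{align}
In particular, $e_s(f)\le r_m(f)+\sqrt\varepsilon\,\sigma(f)$ whenever
$s\ge(m+\log(1/\varepsilon))/\theta(\delta/2)$.
\end{theorem}

\begin{proof}
Center $f$ and take $\phi$ as in \eqref{eq:dual}. Let $S'$ have erasure rate
$1/2$ and be independent of $(X,S,R)$. Let $S''$ be the union of the blocks
contained in $S'$. Given $Z$ and $S'$ the blocks are still independent, and so
$$
\e(\phi\mid Z,S',X_{S''})=\sum_{u\subseteq S'}\phi^Z_u .
$$
The sum is over unions of blocks, including $\emptyset$. Its terms are
conditionally orthogonal and $\Pr(u\subseteq S')=2^{-|u|}$, so its mean square
is $\e\sum_u2^{-|u|}(\phi^Z_u)^2$.

Conditioning on the larger collection $(S,S',R,X_{S\cup S'})$ cannot decrease
this mean square. That conditioning produces $\phi^{S\cup S'}$, and $S\cup S'$
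has erasure rate $\delta/2$. From \eqref{eq:decay},
$$
\e\sum_{|u|\le m}(\phi^Z_u)^2\le2^mF(1-\delta/2)\le2^me^{-(s+1)\theta(\delta/2)} .
$$
Now split $\langle\phi,f\rangle=\e\sum_u\phi^Z_uf^Z_u$ into the terms with
$|u|>m$ and those with $|u|\le m$. The Cauchy--Schwarz inequality bounds these
two parts by the two terms in \eqref{eq:transfer}.
\end{proof}

The next two lemmas provide splittings in which $\delta$ does not depend on $d$.
The first is the shattering argument used in \cite{clv21}.

\begin{lemma}\label{lem:markov}
A law of type (M) is split by $Z=(S,X_S)$ with $\delta=1/(2e\Delta)$. For any
integer $\ell\ge1$, all blocks have size at most $\ell$ with probability at
least $1-d2^{-\ell}$.
\end{lemma}

\begin{proof}
Take as blocks the singletons in $S$ and the connected components of $-S$. A
clique meets at most one component, so the conditional law factors. A block of
size above $\ell$ contains a connected set of $\ell$ erased vertices. By a
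standard count, the graph has at most $d(e\Delta)^\ell$ connected sets of size
$\ell$. Each is erased with probability $\delta^\ell$.
\end{proof}

The second lemma uses the Hubbard--Stratonovich transformation. The proof of its
last claim is the argument of Bauerschmidt and Bodineau \cite{bb}; see also
\cite{ekz}.

\begin{lemma}\label{lem:quad}
A law of type (Q) is split into singletons by a $\delta$-observation $Z$ with
$\delta=2\Phi(-\sqrt B)$. Given $Z$, the law of $X_j$ is proportional to
$\exp((J^{1/2}Z)_jx)\,\nu_j(\mathrm{d}x)$. If $B<1$, then $\mu$ is spectrally
independent with $\eta=B/(1-B)$.
\end{lemma}

\begin{proof}
For every $x\in[-1,1]$, the $\mathcal{N}(\sqrt Bx,1)$ density is at least
$k(y)=\Phi'(|y|+\sqrt B)$, and $\int k(y)\rd y=\delta$. For $j\notin S$, draw
$Y_j$ from the density $k/\delta$. For $j\in S$, draw it from
$(\Phi'(y-\sqrt BX_j)-k(y))/(1-\delta)$. With independent draws, $Y$ is a
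$\delta$-observation, and $Y\sim\mathcal{N}(\sqrt BX,I)$ given $X$. For an
independent $G\sim\mathcal{N}(0,I)$, put
$$
Z=(J/B)^{1/2}Y+(I-J/B)^{1/2}G .
$$
Then $Z\sim\mathcal{N}(J^{1/2}X,I)$ given $X$. The joint law of $(X,Z)$ is
proportional to
$\exp(-|z|^2/2+x^\tran J^{1/2}z)\prod_j\nu_j(\mathrm{d}x_j)\rd z$, which proves
the first two claims.

Now let $B<1$. The density of $Z$ is proportional to $e^{-W}$, where
$W(z)=|z|^2/2-\sum_j\Lambda_j((J^{1/2}z)_j)$ and
$\Lambda_j(t)=\log\int e^{tx}\nu_j(\mathrm{d}x)$. Each $\Lambda_j''$ is a
variance on $[-1,1]$, so it is at most $1$, and $\nabla^2W\succeq(1-B)I$. The
Brascamp--Lieb inequality \cite{bl} then gives
$\var(H(Z))\le\e|\nabla H(Z)|^2/(1-B)$.

Let $g=\sum_jg_j(X_j)$ with bounded $g_j$, and let $H(Z)=\e(g\mid Z)$. Then
$\nabla H=J^{1/2}c$, where $c_j=\cov(g_j,X_j\mid Z)$ satisfies
$c_j^2\le\var(g_j\mid Z)$. Hence
$$
\var(g)=\e\,\var(g\mid Z)+\var(H(Z))
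\le\Bigl(1+\frac B{1-B}\Bigr)\sum_j\e\,\var(g_j\mid Z)
\le\frac{\sum_j\var(g_j)}{1-B}.
$$
This extends to square integrable $g_j$ by density. Conditioning on $X_u$
replaces $J$ by a principal submatrix and tilts the $\nu_j$, giving another law
of type (Q) with the same $B$. Applying the bound to those laws and averaging
gives \eqref{eq:si}.
\end{proof}

\subsection{Decision trees}

When no splitting is available we use the following bound. A pair $(u,x_u)$ is
called a restriction. It turns $f$ into a function of $x_{-u}$.

\begin{theorem}\label{thm:trees}
Let $\mu$ be $\eta$-spectrally independent on finite alphabets, let $|f|\le1$,
and let $S$ have erasure rate $\delta\le1/2$. Suppose that with probability at
least $1-\varepsilon$, the restriction of $f$ by $(S,X_S)$ has a decision tree
of depth at most $m$. Then
$$
e_s(f)\le\sqrt\varepsilon+(d+1)^me^{-(s+1)\theta(\delta)/2}.
$$
\end{theorem}

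\begin{proof}
Call a restriction good if it has such a tree, and fix one tree for each good
restriction. For $v\subseteq-u$ with $|v|\le m$, let $h_{u,v}(x)=f(x)$ if
$(u,x_u)$ is good and its tree reads exactly the inputs in $v$ when run on $x$.
Otherwise let $h_{u,v}(x)=0$. Then $h_{u,v}$ depends only on $x_{u\cup v}$, and
$|h_{u,v}|\le1$.

Take $\phi$ as in \eqref{eq:dual}. The event that $(S,X_S)$ is not good
contributes at most $\sqrt\varepsilon$ to $\e(\phi f)$. Because $\delta\le1/2$,
we have $w(u)\le w(u\cup v)$. So the remaining contribution is
$$
\sum_{|v|\le m}\sum_{u\subseteq-v}w(u)\langle\phi,h_{u,v}\rangle
\le\sum_{|v|\le m}\sum_{u\subseteq-v}w(u\cup v)\Vert\phi^{u\cup v}\Vert
\le(d+1)^m\sqrt{F(1-\delta)} .
$$
Now apply \eqref{eq:decay}.
\end{proof}

\section{Bounds for circuits and other classes}\label{sec:bounds}

We need two published facts about Boolean functions.

The first is the main lemma of \cite{lmn}. For independent uniform bits, a
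circuit of depth $D$ with $M$ gates satisfies
\begin{align}\label{eq:lmn}
\sum_{|u|>t}\sigma^2_u\le2M\,2^{-t^{1/D}/20},\qquad t\ge1 .
\end{align}

The second is Razborov's encoding for the switching lemma, as presented in the
proof of Lemma 1 of \cite{beame}. Fix a DNF of width $w$ on binary inputs and an
integer $m\ge1$. Call a restriction bad if the restricted function has no
decision tree of depth less than $m$. Then there is an injection
$\varrho\mapsto(\varrho',c)$ on the bad restrictions, where $\varrho'$ extends
$\varrho$ by fixing exactly $m$ more inputs, and $c$ lies in a fixed set of size
at most $(4w)^m$. No probability law enters this statement.

In this section $0<\varepsilon\le1/2$, and
$$
L=\log_2(2Md/\varepsilon),\qquad T=\bigl\lceil(80L\log_2q)^{D+1}\bigr\rceil .
$$
We first extend \eqref{eq:lmn} to independent blocks by simulating them with
uniform bits.

\begin{lemma}\label{lem:blocks}
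Let the inputs form independent blocks of size at most $\ell\le L$, with
arbitrary laws. Then a circuit of depth $D$ with $M$ gates has
$\sum_{|u|>T\ell}\sigma^2_u\le4\varepsilon$.
\end{lemma}

\begin{proof}
Write $X_K=Q_K(U_K)$, where the $U_K$ are independent and uniform on $[0,1)$ and
$Q_K$ is a step function with at most $q^\ell$ steps. Round every $U_K$ down to
$n=\lceil\log_2(dq^\ell/\varepsilon)\rceil\le2L\log_2q$ bits, and let $\tilde f$
be the resulting value of the circuit $f$. Rounding changes $X$ with probability
at most $dq^\ell2^{-n}\le\varepsilon$. Thus
$\Vert f-\tilde f\Vert\le\sqrt\varepsilon$.

Suppose that the bottom gates of $f$ are ANDs, the other case being dual. After
rounding, each literal is an AND of some of the $2^n$ full clauses on the $n$
bits of its block. Merging adjacent ANDs shows that $\tilde f$ is a circuit in
uniform bits, of depth $D+1$, with $M'\le M+d2^n$ gates. We have
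$\log_2(2M'/\varepsilon)\le1+L+n\le4L\log_2q$. By \eqref{eq:lmn}, there is a
polynomial $P$ of degree at most $T$ in the bits with
$\Vert\tilde f-P\Vert\le\sqrt\varepsilon$.

By independence of the blocks, $\e(P\mid X)$ is a sum of functions of at most
$T$ blocks each. Also
$\Vert f-\e(P\mid X)\Vert\le\Vert f-P\Vert\le2\sqrt\varepsilon$. Every union of
blocks with $|u|>T\ell$ has more than $T$ blocks, and the claim follows.
\end{proof}

\begin{theorem}\label{thm:circuits}
Let $\mu$ be $\eta$-spectrally independent on alphabets of size at most $q$. Let
$f$ be a circuit of depth $D$ with $M$ gates. Then $e_s(f)\le4\sqrt\varepsilon$
in each of these cases:
\begin{align*}
&\text{$\mu$ is of type (M) and}& s&\ge2(1+\eta)(4e\Delta)^{1+\eta}LT,\\
&\text{$\mu$ is of type (Q) and}& s&\ge2(1+\eta)\Phi(-\sqrt B)^{-(1+\eta)}T,\\
&\text{$\mu$ is of type (N) and}& s&\ge3(1+\eta)L^2(16L/b)^{D(1+\eta)}.
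\end{align*}
\end{theorem}

\begin{proof}
For type (M), use Lemma~\ref{lem:markov} with
$\ell=\lceil\log_2(d/\varepsilon)\rceil\le L$, and let $m=T\ell$.
Lemma~\ref{lem:blocks} applies to the conditional law, except on an event of
probability at most $\varepsilon$. Since $0\le f\le1$, we get
$r_m(f)^2\le5\varepsilon$. Also $\log(1/\varepsilon)\le m$. So
Theorem~\ref{thm:transfer} gives $e_s(f)\le(\sqrt5+1)\sqrt\varepsilon$ for
$s\ge2m/\theta(1/(4e\Delta))$.

For type (Q), argue in the same way using Lemma~\ref{lem:quad}, with $\ell=1$
and $m=T$.

For type (N), let $m=\lceil\log_2(M/\varepsilon)\rceil\le L$ and
$\delta_0=b/(16m)$. At erasure rate $\delta_0$, the restriction
$\varrho=(u,x_u)$ has probability
$(1-\delta_0)^{|u|}\delta_0^{d-|u|}\Pr(X_u=x_u)$. By averaging, the lower bound
$b$ holds given any subset of the other inputs. So if $\varrho'$ extends
$\varrho$ by $m$ inputs, then
$\Pr(\varrho)\le(2\delta_0/b)^m\Pr(\varrho')$. Summing over Razborov's injection
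shows that for a DNF of width at most $m$, the restriction is bad with
probability at most $(8m\delta_0/b)^m=2^{-m}$.

Now reveal the inputs in $D$ rounds. In each round, every hidden input stays
hidden with probability $\delta_0$, independently. Given the earlier rounds, the
hidden inputs have a law of type (N) with the same $b$. Each gate in the first
layer is a DNF of width one, or the negation of one. Suppose that after round
$i$ all gates in layer $i$ have decision trees of depth less than $m$. Then each
gate in layer $i+1$ is a DNF of width at most $m$, or the negation of one, and
the bound above applies in round $i+1$. Adding over gates, the restriction of
$f$ after round $D$ has such a tree with probability at least
$1-M2^{-m}\ge1-\varepsilon$.

The combined erasure rate is $\delta=\delta_0^D\ge(b/(16L))^D$. For the stated
$s$ we have $s\theta(\delta)\ge3L^2\ge2m\log(d+1)+\log(1/\varepsilon)$.
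Theorem~\ref{thm:trees} then gives $e_s(f)\le2\sqrt\varepsilon$.
\end{proof}

\subsection{Learning}

A learner sees independent copies of $(X,Y)$, where $X\sim\mu$ and the binary
label $Y$ depends on $X$ in an arbitrary way. Let $\mathrm{opt}$ be the least
error probability of any member of a class of binary functions. Suppose that the
$\pm1$ version of every member is within $\varepsilon$, in $L^2(\mu)$, of a
polynomial of degree $s$ in $n$ features. Kalai, Klivans, Mansour and Servedio
\cite{kkms} show that $L^1$ polynomial regression then attains expected error at
most $\mathrm{opt}+\varepsilon$, in time polynomial in $n^s$ and
$1/\varepsilon$.

\begin{corollary}\label{cor:learn}
Fix $D$, $q$ and $\eta$, along with $\Delta$, $B$ or $b$. Under any
$\eta$-spectrally independent law of type (M), (Q) or (N), circuits of depth $D$
with $M$ gates can be learned to expected error $\mathrm{opt}+\varepsilon$ in
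time
$$
d^{O(L^{D+2})},\qquad d^{O(L^{D+1})}\qquad\text{or}\qquad d^{O(L^{2+D(1+\eta)})},
$$
respectively.
\end{corollary}

\begin{proof}
Apply Theorem~\ref{thm:circuits} with $\varepsilon^2/64$ in place of
$\varepsilon$, so that $e_s(2f-1)\le\varepsilon$. Use the indicators
$1\{x_j=a\}$ as features.
\end{proof}

\begin{table}[t]
\centering
\caption{\label{tab:models}
Orders of interaction that suffice for circuits of depth $D$. The first four
models are on arbitrary graphs with degrees at most $\Delta$, where
$\Delta\ge3$. The model parameters are held fixed.}
\begin{tabular}{lllll}
\toprule
Model & Range & Type & Source of \eqref{eq:si} & Order $s$\\
\midrule
Hard-core & $\lambda<\lambda_c(\Delta)$ & (M) & \cite{alo,clv20} & $O(L^{D+2})$\\
Ising & $(\Delta-1)\tanh|\beta|<1$ & (Q) & \cite{clv20} & $O(L^{D+1})$\\
Proper colorings & $q>11\Delta/6$ & (M) & \cite{bccpsv,liu} & $O(L^{D+2})$\\
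Matchings & $\lambda>0$ & (M) & \cite{clv21} & $O(L^{D+2})$\\
Sherrington--Kirkpatrick & $\beta<1/4$ & (Q) & Lemma~\ref{lem:quad} & $O(L^{D+1})$\\
\bottomrule
\end{tabular}
\end{table}

Table~\ref{tab:models} lists some models. In each row, the source shown gives
\eqref{eq:si} with $\eta$ independent of $d$. The hard-core model weights an
independent set of size $k$ by $\lambda^k$. Its uniqueness threshold is
$\lambda_c(\Delta)=(\Delta-1)^{\Delta-1}/(\Delta-2)^\Delta$. Matchings are
weighted in the same way, and they form a Markov field on the line graph. The
Ising model has coupling $\beta$ on each edge, so $B\le2|\beta|\Delta$.

The Sherrington--Kirkpatrick model has independent $\mathcal{N}(0,\beta^2/d)$
couplings between all pairs. The eigenvalues of that matrix span an interval of
length $4\beta+o(1)$, so the last row holds with probability tending to one.
Theorem~\ref{thm:circuits} does not need $B<1$, and so it also covers any larger
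$\beta$ for which \eqref{eq:si} holds with bounded $\eta$.

\subsection{Other classes of functions}

The factor lost in Theorem~\ref{thm:transfer} does not involve $d$. For
quadratic models we therefore recover the orders known for product laws.

\begin{corollary}\label{cor:others}
Let $\mu$ be $\eta$-spectrally independent and of type (Q). Let $\sigma(f)\le1$
and $\rho\ge1$. Then $e_s(f)\le2\sqrt\varepsilon$ holds for some $s$ of the
following order, with constants depending only on $B$ and $\eta$.
\begin{enumerate}
\item[(a)] $O(\rho/\varepsilon)$, if $\mathcal{I}(f)\le\rho$.
\item[(b)] $O(\sqrt d/\varepsilon)$, if the inputs are binary and $f$ is
monotone with values in $\{0,1\}$.
\item[(c)] $O(\varepsilon^{-2})$, if the alphabets are finite and $f$ is the
indicator of a halfspace.
\item[(d)] $O(\log(\rho/\varepsilon))$, if the $\nu_j$ have log-concave
densities on $[0,1]$, the mixed partial derivatives $\partial^uf$ are
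continuous, and $\sum_{u\ne\emptyset}\Vert\partial^uf\Vert^2\le\rho$.
\end{enumerate}
\end{corollary}

\begin{proof}
By Theorem~\ref{thm:transfer} and Lemma~\ref{lem:quad}, it is enough to find $m$
of the stated order with $r_m(f)^2\le\varepsilon$.

For (a), we have
$(m+1)r_m(f)^2\le\sum_j\e\,\var(f\mid Z,X_{-j})\le\mathcal{I}(f)$.

For (b), consider a product law with success probabilities $p_j$. Let $\kappa_j$
be the probability that input $j$ is pivotal. Monotonicity gives
$\sigma_{\{j\}}=\kappa_j\sqrt{p_j(1-p_j)}$. Then
$\sum_u|u|\sigma_u^2=\sum_j\kappa_jp_j(1-p_j)\le\frac12\sum_j\sigma_{\{j\}}\le\sqrt d/4$.
So $(m+1)r_m(f)^2\le\sqrt d/4$.

For (c), the noise sensitivity bound of \cite{bow} gives
$\sum_{|u|>m}\sigma^2_u=O(m^{-1/2})$ for every halfspace under every product law
on finite alphabets, with an absolute constant.

For (d), the conditional law of each $X_j$ is log-concave on $[0,1]$. It
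therefore satisfies $\var(g)\le\pi^{-2}\e(g'^2)$, by \cite{pw}. Apply this to
$f_u^Z$ once for each $j\in u$, as in \cite[Lemma 1]{owen} and \cite{rfik}. The
derivative $\partial^uf^Z_u$ is the conditional average of $\partial^uf$ over
$X_{-u}$, so we get $\e((f^Z_u)^2)\le\pi^{-2|u|}\Vert\partial^uf\Vert^2$. Hence
$r_m(f)^2\le\pi^{-2(m+1)}\rho$.
\end{proof}

By part (c) and \cite{kkms}, halfspaces can be learned to error
$\mathrm{opt}+\varepsilon$ under these laws in time $d^{O(\varepsilon^{-4})}$.
Part (d) is a counterpart, for dependent inputs, of the finding in \cite{owen}
that equal weights already force a low superposition dimension. Our norm is
stronger than the one used there, because it does not average $\partial^uf$
before squaring.

\section{Conclusions}\label{sec:conclusions}

A Poincar\'e type inequality for additive functions, holding under every
conditioning, controls interactions of every order. As a result, the theorem of
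Linial, Mansour and Nisan holds for every Markov field of bounded degree and
bounded alphabet whose conditional Gibbs samplers have spectral gaps of optimal
order. No growth condition on the graph is needed. It also holds for dense
models in which the absolute couplings at a site have an unbounded sum.

Some questions are not answered here. Theorem~\ref{thm:main} assumes only
spectral independence, while the bound for circuits also uses one of (M), (Q)
and (N). We do not know whether that second assumption can be dropped. We have
proved no lower bound at or above the uniqueness threshold. Finally, the powers
of $L$ in Table~\ref{tab:models} exceed the power $D$ in \cite{lmn} by one or
two, and we have not tried to make them optimal.

\end{document}
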